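\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}

\begin{document}
\title[Higher eigenvalues, twistor maps, and the Klein bottle]
{Higher Laplace eigenvalues, twistor maps, and the Klein bottle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the supremum $\Lambda_k$ of the product of the $k$th nonzero Laplace eigenvalue and the area, taken over all metrics on a closed nonorientable surface. For the connected sum of $\gamma$ projective planes we prove that $\Lambda_k\leq 8\pi k+4\pi\gamma$ for $k=1,2,3$, and that equality holds when $\gamma\leq k$. This determines the second and third suprema for the Klein bottle, $\Lambda_2=24\pi$ and $\Lambda_3=32\pi$, and gives $\Lambda_3=36\pi$ for $\gamma=3$. The test functions are the coordinates of conformal maps to $S^4$ which come from holomorphic curves of controlled degree in $\CP^3$. We prove a balancing theorem which makes such a map orthogonal to as many as three prescribed functions. The same maps give bounds for the first three Steklov eigenvalues of a nonorientable surface which do not depend on the number of boundary components.
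\end{abstract}

\maketitle

\section{Introduction}

A metric $g$ on a closed connected surface $M$ has Laplace eigenvalues $0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$ and area $A(M)$. The isoperimetric problem for $\lambda_k$ is to find
\[
   \Lambda_k(M)=\sup_g \lambda_k\,A(M),
\]
which is finite by work of Korevaar \cite{Ko}. In 1970 Hersch \cite{H} proved that $\Lambda_1(S^2)=8\pi$. The value of $\Lambda_1$ has since been found for the projective plane (Li and Yau \cite{LY}), the torus (Nadirashvili \cite{N1}), the Klein bottle (Jakobson, Nadirashvili, and Polterovich \cite{JNP}, El Soufi, Giacomini, and Jazar \cite{EGJ}, Cianci, Karpukhin, and Medvedev \cite{CKM}), and the orientable surface of genus two (Nayatani and Shoda \cite{NS}). Less is known for $k\geq2$. We have $\Lambda_k(S^2)=8\pi k$ by Karpukhin, Nadirashvili, Penskoi, and Polterovich \cite{KNPP1}, following Nadirashvili \cite{N2} and Petrides \cite{Pe} for $k=2$. We have $\Lambda_k(\mathbb{RP}^2)=8\pi k+4\pi$ by Karpukhin \cite{K2}, following Nadirashvili and Penskoi \cite{NP} for $k=2$. A recent preprint of Pigazzini \cite{Pi} obtains $\Lambda_2$ for the torus. To our knowledge these are the only values with $k\geq2$ in the literature.

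We write $N_\gamma$ for the connected sum of $\gamma\geq1$ projective planes, so that $N_2$ is the Klein bottle. The general explicit bound which has been available for these surfaces is $\Lambda_k(N_\gamma)\leq16\pi k\lfloor(\gamma+2)/2\rfloor$ (see \cite{K1} for $k=1$ and \cite{KNPP2} for all $k$). For the Klein bottle this is $32\pi k$. In a fixed conformal class, Karpukhin and Stern \cite{KS} and Eddaoudi and Girouard \cite{EG} bound $\lambda_2A$ by four times the conformal volume. Here we prove (Theorem \ref{theorem:upper}) that every metric on $N_\gamma$ satisfies
\[
   \lambda_k\,A\leq 8\pi k+4\pi\gamma,\qquad k=1,2,3.
\]
When $\gamma\leq k$ the bound is approached by $\gamma$ round projective planes and $k-\gamma$ round spheres joined along small circles. We therefore obtain (Theorem \ref{theorem:sharp}) the new values
\[
   \Lambda_2(N_2)=24\pi,\qquad \Lambda_3(N_2)=32\pi,\qquad \Lambda_3(N_3)=36\pi .
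\]
Since $\Lambda_1(N_2)\approx13.37\pi$, the second eigenvalue of the Klein bottle is not maximized by attaching a sphere to the maximizer of the first. This is in contrast with the sphere and the projective plane. We also prove the same bound for the first three Steklov eigenvalues (Theorem \ref{theorem:steklov}).

Our starting point is the method by which Fraser and Schoen \cite{FS} bound the first Steklov eigenvalue, which descends from Szeg\"o, Weinstock, Hersch \cite{H}, and Yang and Yau \cite{YY}. One takes a conformal map whose degree is controlled by the topology, balances it by an automorphism of the target, and uses its coordinates as test functions. We change both the map and the balancing.

A nonorientable surface has no conformal branched covering of $S^2$, so in Section \ref{section:twistor} we use maps to $S^4$. These are twistor projections of holomorphic curves in $\CP^3$, a construction studied by Bryant \cite{Bry} and Friedrich \cite{Fr} and applied to Willmore Klein bottles by Breuning, Hirsch, and M\"ader-Baumdicker \cite{BHM}. The Riemann-Roch theorem supplies a family of them, parametrized by the $2\times(k+1)$ quaternionic matrices, with energy at most $8\pi k+4\pi\gamma$. For $k=1$ our bound is what the argument of Li and Yau \cite{LY} gives for these maps.

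For $k\geq2$ the automorphisms of $S^4$ are too few to make a map orthogonal to $k$ eigenfunctions, and we balance within the whole family instead. That this can be done is the main new point (Theorem \ref{theorem:balance}). The balanced maps of a model problem form, up to rotations, the manifold $(S^3)^{k-1}$, and we show that they cannot disappear under a deformation. For $k=3$ the argument adapts the classical reason why $S^3\times S^3$ with its invariant framing is not a framed boundary, namely its Kervaire invariant (see \cite{KM}, \cite{Bro}). Our proof does not extend to $k\geq4$, and we do not know whether the inequality holds there when $\gamma\geq2$.

\section{Twistor maps of nonorientable surfaces} \label{section:twistor}

We regard $\HH^n$ as the space of quaternionic column vectors, with scalars acting on the right. It is identified with $\C^{2n}$ by $a+jb\mapsto(a,b)$. Left multiplication by a quaternionic matrix is then complex linear, and right multiplication by $j$ is the antilinear map $(a,b)\mapsto(-\bar b,\bar a)$. Let
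\[
   \E=\left\{\begin{pmatrix}t&q\\ \bar q&-t\end{pmatrix}: t\in\R,\ q\in\HH\right\}\cong\R^5,
\]
with squared norm $t^2+|q|^2$ and unit sphere $S^4$. The group $\Sp(2)$ of unitary $2\times2$ quaternionic matrices acts isometrically on $\E$ by $B\mapsto UBU^*$. The Hopf map
\[
   h:\HH^2\to\E,\qquad h(w)=ww^*-\tfrac12|w|^2I,
\]
is equivariant, satisfies $|h(w)|=\frac12|w|^2$, and is a submersion away from the origin. The unit vector
\[
   \eta(w)=2h(w)/|w|^2
\]
depends only on the line $w\HH$. It identifies the quaternionic projective line with $S^4$ in such a way that orthogonal lines become antipodal points. In particular $\eta$ defines a map $\CP^3\to S^4$, the twistor projection.

\begin{lemma} \label{lemma:energy}
Let $\psi$ be a holomorphic map of degree $d$ from a closed Riemann surface to $\CP^3$. Then $\eta\circ\psi$ is weakly conformal, and
\[
   \int|\n(\eta\circ\psi)|^2\,da\leq8\pi d .
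\]
\end{lemma}

\begin{proof}
Give $\CP^3$ the Fubini-Study metric in which a line has area $\pi$. By equivariance it is enough to compute $d\eta$ at the point $w=(1,0)^T$. A tangent vector there has the form $(jc,q)^T$ with $c\in\C$ and $q\in\HH$, and its squared length is $|c|^2+|q|^2$. Its image under $d\eta$ is the element of $\E$ with zero diagonal and upper right entry $2\bar q$. Thus $d\eta$ multiplies lengths by at most $2$. Since $q$ and $qi$ are orthogonal and of equal length, $d\eta$ is weakly conformal on every complex line. The energy of $\psi$ is twice its area, which is $2\pi d$, and the lemma follows.
\end{proof}

Now let $M=N_\gamma$ with an arbitrary metric. Its orientation cover $\tilde M$ is a Riemann surface of genus $\gamma-1$, and the deck transformation $\tau$ is antiholomorphic. The line bundles which appear next are the quaternionic line bundles of real algebraic geometry (see \cite{BHH}); we include a construction.

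\begin{lemma} \label{lemma:curve}
For each $k\geq1$ there is a holomorphic line bundle $L$ of degree $2k+\gamma$ on $\tilde M$, and a holomorphic section $v$ of $L\otimes\C^{2k+2}$, with the following properties. The $2k+2$ components of $v$ are linearly independent over $\C$. If $v$ is written in local frames of $L$ as a vector in $\HH^{k+1}$, then $v(\tau x)\C=v(x)j\,\C$ for all $x\in\tilde M$.
\end{lemma}

\begin{proof}
Right multiplication by $j$ induces an involution of $\CP^1$. A smooth map $\ell:\tilde M\to\CP^1$ with $\ell(\tau x)=\ell(x)j$ is the same as a section of an $S^2$-bundle over $M$. Such a section exists because $M$ is two dimensional and $S^2$ is simply connected. Let $L_0$ be the line bundle with fiber $\ell(x)\subset\C^2$. Multiplication by $j$ is an antilinear lift $J$ of $\tau$ to $L_0$ with $J^2=-1$, and it acts on sections by $(Js)(x)=J(s(\tau x))$. By averaging we find a $J$-invariant connection on $L_0$. Its $(0,1)$ part is a holomorphic structure, and $J$ preserves holomorphic sections since $J$ is antilinear and $\tau$ is antiholomorphic.

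Fix $p\in\tilde M$. For $m\in\Z$ the bundle $\mathcal O(mp+m\tau p)$ carries the antilinear involution $f\mapsto\overline{f\circ\tau}$. Hence $L_m=L_0\otimes\mathcal O(mp+m\tau p)$ again has a lift $J$ with $J^2=-1$, and so $H^0(L_m)$ has even complex dimension. The Riemann-Roch theorem gives
\[
   \dim H^0(L_m)\geq\deg L_m+2-\gamma,
\]
with equality for large $m$. It follows that $\deg L_m=\deg L_0+2m$ has the parity of $\gamma$, and we may take $L=L_m$ of degree $2k+\gamma$. Then $\dim H^0(L)\geq2k+2$, so there are holomorphic sections $s_0,\dots,s_k$ such that $s_0,Js_0,\dots,s_k,Js_k$ are linearly independent. We let $v$ have these components.

If $e$ spans $L_x$ and the pair $(s_i,Js_i)$ equals $(a,b)e$ at $x$, then it equals $(-\bar b,\bar a)Je$ at $\tau x$. This proves the last assertion.
\end{proof}

Let $\M$ be the space of quaternionic $2\times(k+1)$ matrices $Z=(z_0,\dots,z_k)$, with columns $z_i\in\HH^2$ and norm $|Z|^2=\sum|z_i|^2$. The group $\Sp(2)$ acts on $\M$ by left multiplication. We set
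\[
   h(Z)=\sum_{i=0}^k h(z_i)=ZZ^*-\tfrac12|Z|^2I .
\]
If $Z\neq0$, then $Zv$ is a holomorphic section of $L\otimes\C^4$. It is not identically zero, because the components of $v$ are independent. After removal of its finitely many zeros it defines a holomorphic map $\tilde M\to\CP^3$ of degree at most $2k+\gamma$. The line $Zv(x)\HH$ is unchanged when $x$ is replaced by $\tau x$, so we obtain a map
\[
   \Phi_Z=\eta(Zv):M\to S^4,
\]
which is real analytic in isothermal coordinates.

\begin{lemma} \label{lemma:family}
The maps $\Phi_Z$, $Z\neq0$, have the following properties.
\begin{enumerate}
\item $\Phi_Z$ is weakly conformal and $\int_M|\n\Phi_Z|^2\,da\leq8\pi k+4\pi\gamma$.
\item $\Phi_{UZ}=U\Phi_ZU^*$ for $U\in\Sp(2)$.
\item If $Z$ has rank one, then $\Phi_Z$ is constant and is a positive multiple of $h(Z)\neq0$.
\item If $\mu$ is a finite measure on $M$ without atoms and $u\in L^1(\mu)$, then $\int u\,\Phi_Z\,d\mu$ depends continuously on $Z$.
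\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lemma:energy} the energy on $\tilde M$ is at most $8\pi(2k+\gamma)$, and the energy on $M$ is half of that on $\tilde M$. This gives (1), and (2) is the equivariance of $h$. A matrix of rank one has the form $Z=wr$ with $w$ a column and $r$ a row. Then $\Phi_Z=\eta(w)$ and $h(Z)=|r|^2h(w)$, which gives (3). If $Z_m\to Z$, then $\Phi_{Z_m}\to\Phi_Z$ pointwise away from the finitely many zeros of $Zv$. Thus (4) follows from dominated convergence.
\end{proof}

\section{A balancing theorem} \label{section:balance}

Let $S$ be the unit sphere of $\M$. The following theorem takes the place of Hersch's lemma.

\begin{theorem} \label{theorem:balance}
Let $k\in\{1,2,3\}$, and let $F=(F_0,\dots,F_{k-1}):S\to\E^k$ be continuous and $\Sp(2)$-equivariant. Suppose that $F_0(Z)$ is a positive multiple of $h(Z)$ whenever $Z$ has rank one. Then $F$ has a zero.
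\end{theorem}

We will compare $F$ with the model map
\[
   G(Z)=\big(h(Z),\ h(z_1)-h(z_k),\ \dots,\ h(z_{k-1})-h(z_k)\big).
\]
Let $S^\circ\subset S$ be the open set of matrices of rank two. The group $\Sp(2)$, which has dimension $10$, acts freely on $S^\circ$, so the quotient is a manifold of dimension $8k-3$. We write $S^3$ for the group of unit quaternions.

\begin{lemma} \label{lemma:model}
The map $G:S\to\E^k$ is a submersion at each of its zeros. The zeros are the $\Sp(2)$-orbits of the matrices
\begin{equation} \label{eq:zeros}
   \frac1{\sqrt{2k}}\begin{pmatrix}\sqrt k&0&\cdots&0\\0&q_1&\cdots&q_k\end{pmatrix},
   \qquad q_1,\dots,q_k\in S^3 .
\end{equation}
The space $X$ of these orbits is the quotient of $(S^3)^k$ by simultaneous left multiplication, and is diffeomorphic to $(S^3)^{k-1}$.
\end{lemma}

\begin{proof}
The equation $G(Z)=0$ says that $h(z_1)=\dots=h(z_k)=B$ and $h(z_0)=-kB$ for some $B\in\E$, and $B\neq0$ because $Z\neq0$. Thus $z_1,\dots,z_k$ have equal length and lie on one quaternionic line, while $z_0$ lies on the orthogonal line and $|z_0|^2=k|z_1|^2$. An element of $\Sp(2)$ puts $Z$ in the form (\ref{eq:zeros}), and the elements which preserve this form are $\mathrm{diag}(1,q)$ with $q\in S^3$.

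No column of such a matrix vanishes, so $Z\mapsto(h(z_0),\dots,h(z_k))$ is a submersion there. Hence so is $G$ as a map on $\M$. Since $G$ is homogeneous, its radial derivative vanishes at a zero, and its restriction to $S$ is also a submersion there.
\end{proof}

Suppose now that $F$ is as in Theorem \ref{theorem:balance} and has no zero. Let $\chi:[0,1]\to[0,1]$ be a smooth function which vanishes near $0$ and has $\chi(1)=1$, and consider the equivariant homotopy
\[
   (1-\chi(t))\,G+\chi(t)\,F .
\]
At a matrix of rank one its first component is a positive multiple of $h(Z)\neq0$. Its zeros therefore form a compact subset of $S^\circ\times[0,1)$.

Over $(S^\circ/\Sp(2))\times[0,1]$ the homotopy is a section of a vector bundle of rank $5k$. We approximate it by a smooth section which is transverse to zero, still has its zeros in a compact subset of $\{t<1\}$, and is unchanged for small $t$. The last requirement can be met by Lemma \ref{lemma:model}. The zero set is a compact manifold $Y$ with
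\[
   \dim Y=3k-2,\qquad \p Y=X .
\]

Let $P\subset S^\circ\times[0,1]$ be the principal $\Sp(2)$-bundle over $Y$. Let $V$, $E$, and $\mathfrak g$ be the real vector bundles associated with $P$ and the representations $\HH^2$, $\E$, and $\mathfrak{sp}(2)$. At a point of $P$ the Euclidean space $\M\oplus\R$ is the orthogonal sum of four subspaces:
\begin{itemize}
\item the horizontal lift of $TY$;
\item the tangent space of the orbit, which is identified with $\mathfrak{sp}(2)$ by the action;
\item the normal space of $P$ in $S\times[0,1]$, which is identified with $\E^k$ by the differential of the homotopy;
\item the radial line.
\end{itemize}
This decomposition is equivariant, and so it gives an isomorphism of bundles over $Y$,
\begin{equation} \label{eq:tangent}
   \Theta:\ TY\oplus\mathfrak g\oplus E^{k}\oplus\R\longrightarrow V^{k+1}\oplus\R .
\end{equation}

We need the low Stiefel-Whitney classes of these bundles; for the standard facts about such classes used below we refer to \cite{MS}. Since $B\Sp(2)$ is $3$-connected, the classes $w_1,w_2,w_3$ vanish for every bundle associated with a principal $\Sp(2)$-bundle. Moreover, for every principal $\Sp(2)$-bundle,
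\begin{equation} \label{eq:w4}
   w_4(V)=w_4(E)=w_4(\mathfrak g).
\end{equation}
Indeed, the inclusion $q\mapsto\mathrm{diag}(q,1)$ of $\Sp(1)$ induces an isomorphism on $H^4$ of the classifying spaces. The three representations restrict to $\HH\oplus\R^4$, $\HH\oplus\R$, and $\HH\oplus\mathrm{Im}\,\HH\oplus\R^3$, and $\mathrm{Im}\,\HH$ has rank three, so its $w_4$ vanishes.

For $k\geq2$ and $1\leq i\leq k$, let $\alpha_i\subset X$ be the three-sphere obtained from (\ref{eq:zeros}) by letting $q_i$ vary and setting the other $q_m$ equal to $1$.

\begin{lemma} \label{lemma:spheres}
If $k=2$ or $3$, then each $\alpha_i$ represents a nonzero class in $H_3(Y;\Z_2)$.
\end{lemma}

\begin{proof}
Fix $i$ and write $\alpha_i=\alpha$. Let $R_q$ be the linear isometry of $\M$ which multiplies the column $z_i$ on the right by $q\in S^3$. It commutes with $\Sp(2)$ and satisfies $G\circ R_q=G$. Choose $l\in\{1,\dots,k\}$ with $l\neq i$. The coordinates $q_l^{-1}q_m$, $m\neq l$, with $q_l^{-1}q_i$ listed first, identify $X$ with $S^3\times(S^3)^{k-2}$. In these coordinates $\alpha=S^3\times\{1\}$, and $R_q$ acts by right multiplication on the first factor.

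Let $D$ be the closed unit ball of $\HH$, and form the closed manifold
\[
   W=Y\cup_X\big(D\times(S^3)^{k-2}\big).
\]
By (\ref{eq:tangent}) the classes $w_1,w_2,w_3$ of $Y$ vanish. By excision $H^m(W,Y;\Z_2)=0$ for $m\leq3$, so these classes vanish for $W$ also. Wu's formula then shows that $w_4(W)$ is the fourth Wu class of $W$. This is zero because $\dim W=3k-2<8$. Thus
\begin{equation} \label{eq:wu}
   w_4(TW)=0 .
\end{equation}

Let $Y'=Y\cup_\alpha(D\times\{1\})\subset W$. Let $Z^0$ be the matrix (\ref{eq:zeros}) with all $q_m=1$. The section $q\mapsto R_qZ^0$ trivializes $P$ over $\alpha$, and we use it to extend $P$ over $Y'$ as a trivial bundle on $D$. Consider on $Y'$ the bundles
\[
   \xi=TW\oplus\mathfrak g\oplus E^k\oplus\R,\qquad \xi'=V^{k+1}\oplus\R .
\]
Their first three Stiefel-Whitney classes vanish, so (\ref{eq:w4}) and (\ref{eq:wu}) give
\begin{equation} \label{eq:difference}
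   w_4(\xi-\xi')=\big(1+k+(k+1)\big)\,w_4(V)=0 .
\end{equation}

On the other hand, $\Theta$ identifies $\xi$ with $\xi'$ over $Y$, and both bundles are trivialized over $D$. For $TW$ we use the product trivialization $\HH\oplus T_1(S^3)^{k-2}$, in which the direction $\p_t$ along $\alpha$ corresponds to the radial direction of $D$. In these trivializations the restriction of $\Theta$ to $\alpha$ is a map $c:S^3\to GL(8k+9,\R)$. The virtual bundle $\xi-\xi'$ is the pullback, under the collapsing map
\[
   \pi:Y'\to Y'/Y=S^4,
\]
of the stable bundle with clutching map $c$.

We now compute $c$. For small $t$ the homotopy is equal to $G$, so $R_q$ carries the four subspaces which define $\Theta$ at $Z^0$ to those at $R_qZ^0$. It respects the identifications with $\mathfrak{sp}(2)$, $\E^k$, and the radial line. Let $r_q$ denote right multiplication by $q$ on $\HH$. The differential of $R_q$ on $TX$, together with the identity on $\p_t$, acts on $\HH\oplus T_1(S^3)^{k-2}$ as $r_q\oplus1$. Therefore
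\[
   c(q)=(R_q\oplus1)\;c(1)\;(r_q\oplus1)^{-1}.
\]
The map $q\mapsto r_q$ generates the stable group $\pi_3(SO)=\Z$. The map $R_q$ is the direct sum of two copies of $r_q$ and an identity, since the column $z_i$ has two entries. Hence $q\mapsto c(q)c(1)^{-1}$ represents $2-1=1$ times a generator. The corresponding bundle on $S^4$ is stably a quaternionic Hopf bundle, whose $w_4$ is the nonzero class $y\in H^4(S^4;\Z_2)$. By (\ref{eq:difference}) we conclude that $\pi^*y=0$.

The exact sequence
\[
   H^3(Y;\Z_2)\to H^4(Y',Y;\Z_2)\xrightarrow{\ \pi^*\ }H^4(Y';\Z_2)
\]
now shows that the first map is nonzero. Under the identification of $H^4(Y',Y;\Z_2)$ with $H^3(\alpha;\Z_2)$, this map is restriction to $\alpha$. Thus $[\alpha]\neq0$ in $H_3(Y;\Z_2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:balance}]
If $F$ has no zero, we have the compact manifold $Y$ constructed above. For $k=1$ it is a one-manifold whose boundary is a single point, which is impossible. For $k=2$ we have $\alpha_1=X=\p Y$, which contradicts Lemma \ref{lemma:spheres}.

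For $k=3$ we have $\p Y=S^3\times S^3$. By Poincar\'e-Lefschetz duality the kernel of
\[
   H_3(\p Y;\Z_2)\to H_3(Y;\Z_2)
\]
has half the dimension of $H_3(\p Y;\Z_2)=\Z_2\oplus\Z_2$, so it contains a nonzero class. In the coordinates $(q_3^{-1}q_1,q_3^{-1}q_2)$ the spheres $\alpha_1$, $\alpha_2$, $\alpha_3$ are the two factors and the diagonal. They represent all three nonzero classes, so one of them lies in the kernel. This again contradicts Lemma \ref{lemma:spheres}.
\end{proof}

\begin{remark}
The hypothesis $k\leq3$ enters through the inequality $\dim W<8$ and through the last step of the proof. The obstruction which we detect is modeled on the power $\nu^{k-1}$ of the quaternionic Hopf class in the stable homotopy groups of spheres. Since $\nu^4=0$, we do not expect Theorem \ref{theorem:balance} to hold for all $k$.
\end{remark}

\section{Upper bounds for Laplace and Steklov eigenvalues} \label{section:upper}

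We first combine the results of the last two sections.

\begin{lemma} \label{lemma:test}
Let $M=N_\gamma$ with any metric, let $k\in\{1,2,3\}$, and let $\mu$ be a nonzero finite measure on $M$ without atoms. Let $u_0=1$ and let $u_1,\dots,u_{k-1}\in L^1(\mu)$ be real valued. Then there is a nonconstant, weakly conformal, real analytic map $\Phi:M\to S^4$ such that
\[
   \int_M|\n\Phi|^2\,da\leq8\pi k+4\pi\gamma
   \qquad\text{and}\qquad
   \int_Mu_i\,\Phi\,d\mu=0,\quad i=0,\dots,k-1 .
\]
\end{lemma}

\begin{proof}
Set $F_i(Z)=\int_Mu_i\Phi_Z\,d\mu$. By parts (2), (3), and (4) of Lemma \ref{lemma:family}, the map $F$ satisfies the hypotheses of Theorem \ref{theorem:balance}. We take $\Phi=\Phi_Z$ for a zero $Z$ of $F$. The energy bound and conformality are part (1) of that lemma. The map is not constant, since it has unit length and mean zero.
\end{proof}

\begin{theorem} \label{theorem:upper}
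For every metric on $M=N_\gamma$ and for $k=1,2,3$ we have
\[
   \lambda_k\,A(M)\leq8\pi k+4\pi\gamma .
\]
Equality implies that, after rescaling the metric, $M$ has an isometric minimal immersion into $S^4$ by eigenfunctions with eigenvalue $\lambda_k$.
\end{theorem}

\begin{proof}
Apply Lemma \ref{lemma:test} with $\mu$ the area measure and with $u_0,\dots,u_{k-1}$ orthogonal eigenfunctions for $\lambda_0,\dots,\lambda_{k-1}$. Each of the five coordinates $\Phi^m$ of $\Phi$ is orthogonal to these eigenfunctions, so
\[
   \lambda_k\int_M(\Phi^m)^2\,da\leq\int_M|\n\Phi^m|^2\,da .
\]
Summing over $m$ and using $|\Phi|=1$ we obtain
\[
   \lambda_k\,A(M)\leq\int_M|\n\Phi|^2\,da\leq8\pi k+4\pi\gamma .
\]

If equality holds, then $\Delta\Phi+\lambda_k\Phi=0$, and since $|\Phi|=1$ this gives $|\n\Phi|^2=\lambda_k$. Thus $\Phi$ is a harmonic map to $S^4$. It is also weakly conformal, so it pulls the round metric back to $\frac12\lambda_kg$ and is a minimal immersion.
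\end{proof}

Let $\Sigma$ be a compact connected surface with nonempty boundary, and let $0=\sigma_0<\sigma_1\leq\sigma_2\leq\cdots$ be its Steklov eigenvalues. We say that $\Sigma$ is nonorientable of genus $\gamma$ if attaching a disk to each boundary component produces $N_\gamma$.

\begin{theorem} \label{theorem:steklov}
Let $\Sigma$ be nonorientable of genus $\gamma$, with any metric and any number of boundary components. For $k=1,2,3$ we have
\[
   \sigma_k\,L(\p\Sigma)<8\pi k+4\pi\gamma .
\]
\end{theorem}

\begin{proof}
Extend the metric smoothly to the closed surface $M=N_\gamma$. Apply Lemma \ref{lemma:test} with $\mu$ the arclength measure of $\p\Sigma$ and with $u_0,\dots,u_{k-1}$ orthogonal Steklov eigenfunctions for $\sigma_0,\dots,\sigma_{k-1}$. The variational characterization of $\sigma_k$, applied to each coordinate of $\Phi$, gives
\[
   \sigma_k\,L(\p\Sigma)\leq\int_\Sigma|\n\Phi|^2\,da .
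\]
Since $\Phi$ is real analytic and nonconstant, it has positive energy on $M\setminus\Sigma$. The right hand side is therefore strictly less than $8\pi k+4\pi\gamma$.
\end{proof}

\section{The sharp cases} \label{section:sharp}

The matching lower bound comes from the standard gluing construction, as in Colbois and El Soufi \cite{CE}.

\begin{lemma} \label{lemma:lower}
If $k\geq\gamma$, then $\Lambda_k(N_\gamma)\geq8\pi k+4\pi\gamma$.
\end{lemma}

\begin{proof}
A round projective plane with $\lambda_1=1$ has area $12\pi$, and a round sphere with $\lambda_1=1$ has area $8\pi$. Take $\gamma$ of the former and $k-\gamma$ of the latter, so that the total area is $8\pi k+4\pi\gamma$. Join these $k$ surfaces in a chain by removing geodesic disks of circumference $\epsilon$ and identifying the boundary circles isometrically. The result is $N_\gamma$ with a metric which is continuous in collar coordinates.

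A function orthogonal to the characteristic functions of the $k$ pieces has mean zero on each piece. By the min-max principle, $\lambda_k$ is therefore at least the smallest of the first nonzero Neumann eigenvalues of the pieces. The Neumann eigenvalues of a closed surface with finitely many small geodesic disks removed converge to the eigenvalues of the closed surface as the radii tend to zero (see \cite{RT}, \cite{An}). Hence
\[
   \liminf_{\epsilon\to0}\lambda_k\,A\geq8\pi k+4\pi\gamma .
\]
Finally, a continuous metric is a uniform limit of smooth metrics, and $\lambda_kA$ is continuous under uniform convergence of the metric.
\end{proof}

Together with Theorem \ref{theorem:upper} this proves the following.

\begin{theorem} \label{theorem:sharp}
If $1\leq\gamma\leq k\leq3$, then $\Lambda_k(N_\gamma)=8\pi k+4\pi\gamma$. In particular the Klein bottle has $\Lambda_2=24\pi$ and $\Lambda_3=32\pi$, and $\Lambda_3(N_3)=36\pi$.
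\end{theorem}

\begin{remark}
For $\gamma=1$ this recovers the values $12\pi$, $20\pi$, and $28\pi$ found in \cite{LY}, \cite{NP}, and \cite{K2}. The proof given here does not use the existence of maximizing metrics.
\end{remark}

\begin{corollary}
If $1\leq\gamma\leq k\leq3$, then the supremum of $\sigma_kL(\p\Sigma)$ over all compact nonorientable surfaces of genus $\gamma$, with any number of boundary components, is $8\pi k+4\pi\gamma$. It is not attained.
\end{corollary}

\begin{proof}
Girouard and Lagac\'e \cite{GL} prove that every closed Riemannian surface $M$ contains a sequence of domains, each the complement of finitely many disjoint disks, along which $\sigma_kL$ converges to $\lambda_kA(M)$. The corollary follows from this, Lemma \ref{lemma:lower}, and Theorem \ref{theorem:steklov}.
\end{proof}

\begin{thebibliography}{KNPP2}

\bibitem[An]{An} C. Ann\'e, \emph{Spectre du laplacien et \'ecrasement d'anses}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{20} (1987).

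\bibitem[BHH]{BHH} I. Biswas, J. Huisman, J. Hurtubise, \emph{The moduli space of stable vector bundles over a real algebraic curve}, Math. Ann. \textbf{347} (2010).

\bibitem[BHM]{BHM} P. Breuning, J. Hirsch, E. M\"ader-Baumdicker, \emph{Existence of minimizing Willmore Klein bottles in Euclidean four-space}, Geom. Topol. \textbf{21} (2017).

\bibitem[Bro]{Bro} W. Browder, \emph{The Kervaire invariant of framed manifolds and its generalization}, Ann. of Math. \textbf{90} (1969).

\bibitem[Bry]{Bry} R. Bryant, \emph{Conformal and minimal immersions of compact surfaces into the 4-sphere}, J. Differential Geom. \textbf{17} (1982).

\bibitem[CKM]{CKM} D. Cianci, M. Karpukhin, V. Medvedev, \emph{On branched minimal immersions of surfaces by first eigenfunctions}, Ann. Global Anal. Geom. \textbf{56} (2019).

\bibitem[CE]{CE} B. Colbois, A. El Soufi, \emph{Extremal eigenvalues of the Laplacian in a conformal class of metrics: the `conformal spectrum'}, Ann. Global Anal. Geom. \textbf{24} (2003).

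\bibitem[EG]{EG} M. Eddaoudi, A. Girouard, \emph{Upper bounds for the second nonzero eigenvalue of the Laplacian via folding and conformal volume}, preprint, 2025.

\bibitem[EGJ]{EGJ} A. El Soufi, H. Giacomini, M. Jazar, \emph{A unique extremal metric for the least eigenvalue of the Laplacian on the Klein bottle}, Duke Math. J. \textbf{135} (2006).

\bibitem[FS]{FS} A. Fraser, R. Schoen, \emph{The first Steklov eigenvalue, conformal geometry, and minimal surfaces}, Adv. Math. \textbf{226} (2011).

\bibitem[Fr]{Fr} T. Friedrich, \emph{On surfaces in four-spaces}, Ann. Global Anal. Geom. \textbf{2} (1984).

\bibitem[GL]{GL} A. Girouard, J. Lagac\'e, \emph{Large Steklov eigenvalues via homogenisation on manifolds}, Invent. Math. \textbf{226} (2021).

\bibitem[H]{H} J. Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris S\'er. A-B \textbf{270} (1970).

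\bibitem[JNP]{JNP} D. Jakobson, N. Nadirashvili, I. Polterovich, \emph{Extremal metric for the first eigenvalue on a Klein bottle}, Canad. J. Math. \textbf{58} (2006).

\bibitem[K1]{K1} M. Karpukhin, \emph{Upper bounds for the first eigenvalue of the Laplacian on non-orientable surfaces}, Int. Math. Res. Not. (2016).

\bibitem[K2]{K2} M. Karpukhin, \emph{Index of minimal spheres and isoperimetric eigenvalue inequalities}, Invent. Math. \textbf{223} (2021).

\bibitem[KNPP1]{KNPP1} M. Karpukhin, N. Nadirashvili, A. Penskoi, I. Polterovich, \emph{An isoperimetric inequality for Laplace eigenvalues on the sphere}, J. Differential Geom. \textbf{118} (2021).

\bibitem[KNPP2]{KNPP2} M. Karpukhin, N. Nadirashvili, A. Penskoi, I. Polterovich, \emph{Conformally maximal metrics for Laplace eigenvalues on surfaces}, Surveys in Differential Geometry \textbf{24} (2022).

\bibitem[KS]{KS} M. Karpukhin, D. Stern, \emph{Min-max harmonic maps and a new characterization of conformal eigenvalues}, J. Eur. Math. Soc. \textbf{26} (2024).

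\bibitem[KM]{KM} M. Kervaire, J. Milnor, \emph{Groups of homotopy spheres I}, Ann. of Math. \textbf{77} (1963).

\bibitem[Ko]{Ko} N. Korevaar, \emph{Upper bounds for eigenvalues of conformal metrics}, J. Differential Geom. \textbf{37} (1993).

\bibitem[LY]{LY} P. Li, S.-T. Yau, \emph{A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math. \textbf{69} (1982).

\bibitem[MS]{MS} J. Milnor, J. Stasheff, \emph{Characteristic classes}, Ann. of Math. Studies \textbf{76}, Princeton, 1974.

\bibitem[N1]{N1} N. Nadirashvili, \emph{Berger's isoperimetric problem and minimal immersions of surfaces}, Geom. Funct. Anal. \textbf{6} (1996).

\bibitem[N2]{N2} N. Nadirashvili, \emph{Isoperimetric inequality for the second eigenvalue of a sphere}, J. Differential Geom. \textbf{61} (2002).

\bibitem[NP]{NP} N. Nadirashvili, A. Penskoi, \emph{An isoperimetric inequality for the second non-zero eigenvalue of the Laplacian on the projective plane}, Geom. Funct. Anal. \textbf{28} (2018).

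\bibitem[NS]{NS} S. Nayatani, T. Shoda, \emph{Metrics on a closed surface of genus two which maximize the first eigenvalue of the Laplacian}, C. R. Math. Acad. Sci. Paris \textbf{357} (2019).

\bibitem[Pe]{Pe} R. Petrides, \emph{Maximization of the second conformal eigenvalue of spheres}, Proc. Amer. Math. Soc. \textbf{142} (2014).

\bibitem[Pi]{Pi} A. Pigazzini, \emph{The Kao-Lai-Osting conjecture for the second Laplace eigenvalue on Riemannian two-tori}, arXiv:2611.31024.

\bibitem[RT]{RT} J. Rauch, M. Taylor, \emph{Potential and scattering theory on wildly perturbed domains}, J. Funct. Anal. \textbf{18} (1975).

\bibitem[YY]{YY} P. Yang, S.-T. Yau, \emph{Eigenvalues of the Laplacian of compact Riemann surfaces and minimal submanifolds}, Ann. Scuola Norm. Sup. Pisa \textbf{7} (1980).

\end{thebibliography}

\end{document}
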